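\documentclass[a4paper,11pt]{article}
\usepackage[width=15cm]{geometry}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathscr C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\DD}{\mathsf D}
\newcommand{\ww}{\mathsf w}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The limit of regularisation by fractional noise\\
and the emergence of Brownian motion}
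\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\dd X_t=b(X_t)\dd t+\dd B_t$ in dimension $d\ge3$, where
$B$ is a fractional Brownian motion of Hurst index $H<1/2$ and $b$ is a periodic
isotropic Gaussian vector field of regularity $\alpha$. Scaling suggests that
the noise regularises the equation whenever $\alpha>1-1/H$. We prove that the
true threshold is the larger exponent $-1/2H$, and we determine what happens
between the two. If $1-1/H<\alpha\le-1/2H$, the solutions of the mollified
equations have no limit point. Slowed down by an explicit diverging factor, they
converge to a standard Brownian motion independent of both $b$ and $B$. If
instead the drift is suitably damped, they converge to the sum of $B$ and an
independent Brownian motion, for every $\alpha\le-1/2H$. For $\alpha>-1/2H$ they
converge without any correction.
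\end{abstract}

\tableofcontents

\section{Introduction}

Building on the work of Davie~\cite{Davie}, Catellier and Gubinelli~\cite{CG}
studied the equation
\begin{equation}\label{eq:ode}
X_t=x+\int_0^t b(X_s)\,\dd s+B_t,
\end{equation}
where $B$ is a $d$-dimensional fractional Brownian motion (fBm) of Hurst index
$H$ and $b$ lies in the H\"older--Besov space $\CC^\alpha$. They found that the
\emph{averaged field} $y\mapsto\int_0^tb(y+B_s)\dd s$ has almost $1/2H$ more
derivatives than $b$ (we write $1/2H$ for $1/(2H)$). It is therefore a function
when $\alpha>-1/2H$, and they obtained existence and uniqueness
for~\eqref{eq:ode} when $\alpha>1-1/2H$.

Much of the later work asks how rough the drift can be. The natural candidate
comes from scaling: the drift is negligible at small scales precisely when
$\alpha>1-1/H$. For drifts in $L^p$ the corresponding condition $d/p<1/H-1$ is
indeed the optimal one for weak existence~\cite{BLMy}. For $H<1/2$, and with
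additional integrability conditions, it also gives strong
well-posedness~\cite{BLMa}. In the scale $\CC^\alpha$, weak
existence~\cite{ART,GG} and, for $H\le1/2$, weak uniqueness~\cite{BM} are known
when $\alpha>1/2-1/2H$. Pathwise uniqueness can fail below $1-1/2H$ for
time-dependent drifts~\cite{HR}. For Brownian and stable noise one can treat
rougher drifts when they carry extra structure, as samples of Gaussian fields
do~\cite{DD,CC,KP}. By analogy with singular stochastic PDEs, one might expect
Gaussian drifts to be admissible all the way down to $1-1/H$.

We show that this is false for every $H<1/2$. The equation breaks down at
$\alpha=-1/2H$, where the averaged field ceases to exist, and we describe the
solutions in the whole remaining subcritical range. Throughout the paper
\[ d\ge3,\qquad 0<H<1/2 . \]
Let $\xi=\sum_{q\in\ZZ^d}\hat\xi_qe^{iq\cdot x}$ be an $\RR^d$-valued white noise
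on $\TT^d=(\RR/2\pi\ZZ)^d$, independent of $B$, with
$\EE[\hat\xi_q\otimes\hat\xi_{-q}]=\mathrm{Id}$.

\begin{definition}
A \emph{symbol} is a map $\sigma:\ZZ^d\to\RR^{d\times d}$ of at most polynomial
growth with $\sigma(0)=0$ and $\sigma(-q)=\sigma(q)$. We set
\[ b_\sigma(x)=\sum_q\sigma(q)\hat\xi_qe^{iq\cdot x},\qquad
\|\sigma\|_\alpha=\sup_{q\ne0}|q|^{\alpha+d/2}|\sigma(q)| . \]
The symbol is \emph{isotropic} if $\sum_{|q|=R}\sigma(q)\sigma(q)^{\mathsf T}$ is
a multiple of the identity for every $R$. If in addition
$|\sigma(q)|\asymp|q|^{-\alpha-d/2}$, we call $b_\sigma$ a \emph{Gaussian drift
of regularity $\alpha$}.
\end{definition}

Such a drift lies almost surely in $\CC^{\alpha'}$ for all $\alpha'<\alpha$.
Examples are $(-\Delta)^{-\alpha/2-d/4}\xi$, its divergence-free part and its
gradient part. To a rapidly decreasing symbol we attach the Green--Kubo constant
\begin{equation}\label{eq:GK}
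\DD(\sigma)=\frac2d\int_0^\infty\EE[b_\sigma(0)\cdot b_\sigma(B_t)]\,\dd t
=\frac{2^{1+1/2H}\,\Gamma(1+1/2H)}{d}\sum_{q\neq0}\frac{|\sigma(q)|^2}{|q|^{1/H}} .
\end{equation}

Fix a Gaussian drift $b=b_\sigma$ of regularity $\alpha$ and a radial Schwartz
function $\rho$ of integral one. The mollified drift
$b^\eps=\eps^{-d}\rho(\cdot/\eps)*b$ has symbol
$\sigma_\eps(q)=\hat\rho(\eps q)\sigma(q)$. Let $X^\eps$ solve~\eqref{eq:ode} with
drift $b^\eps$, and put $\DD_\eps=\DD(\sigma_\eps)$. As $\eps\to0$,
\[ \DD_\eps\asymp\eps^{2\alpha+1/H}\quad\text{if }\alpha<-1/2H,\qquad
\DD_\eps\asymp\log(1/\eps)\quad\text{if }\alpha=-1/2H . \]
Our limit theorems are quenched. For continuous processes on $[0,1]$ we write
$Z^\eps\Rightarrow Z$ if
\[ \sup_{x\in\RR^d}\mathsf d\big(\mathrm{Law}(Z^\eps\mid\xi),\mathrm{Law}(Z)\big)\to0
\quad\text{in probability}, \]
where $x$ is the initial condition and $\mathsf d$ is the bounded Lipschitz
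distance. The limit is thus independent of $\xi$. We denote by $W$ a standard
Brownian motion independent of $B$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $1-1/H<\alpha\le-1/2H$. For any choice of times
$T_\eps\in[\DD_\eps^{-1/(1-2H)},\DD_\eps^{-1}]$,
\[ \Big(\frac1{\sqrt{\DD_\eps T_\eps}}\int_0^{tT_\eps}b^\eps(X^\eps_s)\,\dd s,\
\frac{B_{tT_\eps}}{T_\eps^H}\Big)_{t\in[0,1]}\Rightarrow(W,B). \]
In particular $(X^\eps_{t/\DD_\eps}-x)_{t\in[0,1]}\Rightarrow W$, and the laws of
$X^\eps$ are not tight in $C([0,1];\RR^d)$ along any sequence $\eps\to0$.
\end{theorem}

The mechanism is invisible to the scaling argument. Along $B$, the Fourier mode
$q$ of the drift decorrelates in a time $|q|^{-1/H}$, and afterwards it acts as a
small Brownian forcing. This forcing is negligible at the scale where it is
created. Since $H<1/2$, it overtakes $B$ at larger scales. At time
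$\DD_\eps^{-1/(1-2H)}$ the two have the same size, and from then on the motion is
dominated by a noise which the equation has itself produced.

Damping the drift moves this crossover to times of order one. No lower bound on
$\alpha$ is then needed.

\begin{theorem}\label{th:weak}
Let $\alpha\le-1/2H$ and let $\tilde X^\eps$ solve~\eqref{eq:ode} with drift
$\DD_\eps^{-1/2}b^\eps$. Then $(\tilde X^\eps-x,B)\Rightarrow(B+W,B)$.
\end{theorem}

A simpler version of the same argument shows that the transition occurs exactly
at $-1/2H$.

\begin{theorem}\label{th:above}
Let $\alpha>-1/2H$. There are random probability measures $\mathbf Q_x$ on
$C([0,1];\RR^{2d})$, which do not depend on $\rho$, such that
\[ \sup_x\mathsf d\big(\mathrm{Law}(X^\eps-x-B,\,B\mid\xi),\mathbf Q_x\big)\to0
\quad\text{in probability}. \]
Moreover there is $\gamma>1/2$ such that, almost surely and for every $x$, the
first component is $\gamma$-H\"older continuous under $\mathbf Q_x$.
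\end{theorem}

Above the threshold the limit is therefore a controlled path in the sense
of~\cite{CG}. As an illustration, take for $b$ a white noise of zero mean, so
that $\alpha=-d/2$. The equation is subcritical for $H<2/(d+2)$. Its
approximations converge for $H<1/d$, and they blow up as in
Theorem~\ref{th:main} for $1/d\le H<2/(d+2)$. The results also have a
large-scale form (Remark~\ref{rem:large}): a weak smooth random drift makes the
subdiffusive fBm diffusive, up to times given by an arbitrary power of the
inverse coupling constant.

The closest earlier results concern divergent variances. Hairer~\cite{Hairer}
treated the KPZ equation with very rough noise and equations with multiplicative
fractional noise of index $H\le1/4$; see also~\cite{GT}. There, as in
Theorem~\ref{th:weak}, damping produces a new independent noise. The quadratic
form~\eqref{eq:GK} appears in the central limit theorem of Hu, Nualart and
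Xu~\cite{HNX} for additive functionals of fBm, where the functional does not act
back on the path. Diffusion limits in weak random velocity fields go back to
Kesten and Papanicolaou~\cite{KeP}. The difficulty specific to
Theorem~\ref{th:main} is that there is no damping. The solution has to be followed
through an unbounded number of scales on which it is not a perturbation of $B$,
and it is not a Markov process.

The proof has three ingredients. First, after conditioning on an auxiliary
Gaussian sequence, the Faber--Schauder coefficients of $B$ become independent.
This gives an exact recursion for transition kernels on dyadic intervals.
Second, we expand these kernels around $B+\sqrt DW$ rather than $B$, where $D$
solves a self-consistent equation of mode-coupling type. Third, we bound all
terms of the expansion by induction, using the Gaussian Poincar\'e inequality.
This use of the Poincar\'e inequality is borrowed from~\cite{LOTT,HS}. Expanding
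an effective equation scale by scale is in the spirit of~\cite{Kup,Duch}.
Renormalising the diffusivity is a standard idea for Markov processes in random
environments~\cite{BK,SZ,ABK}. A renormalisation group based on the
Faber--Schauder system is used for another purpose in~\cite{CM}.

We do not treat $d\le2$, where the exponent $p$ of Section~\ref{sec:scales} does
not exist, nor the undamped equation with $\alpha\le1-1/H$. In
Theorem~\ref{th:above}, uniqueness means only independence of the mollifier.

Section~\ref{sec:kernels} constructs the kernels and their expansion.
Section~\ref{sec:avg} estimates the terms of the expansion.
Section~\ref{sec:conv} bounds the remainder and proves the theorems.

\subsection{Notations}

The components of $B$ are independent, with $\EE|B^i_t-B^i_s|^2=|t-s|^{2H}$. The
torus carries the normalised Lebesgue measure, matrices carry the
Hilbert--Schmidt norm, and $\langle u\rangle=1+|u|$. The letter $\cN$, with or
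without indices, denotes independent standard Gaussian vectors in $\RR^d$. We
write $\EE_\xi$ for integration in $\xi$ alone. For an interval $I=[s,t]$ with left
and right halves $I_-,I_+$ and a path $Y$, we put $Y_I=Y_t-Y_s$ and call
$(Y_{I_-}-Y_{I_+})/2$ the \emph{midpoint displacement} of $Y$ on $I$.

We use the Gaussian Poincar\'e inequality in the following form~\cite{Pisier}. If
$\zeta$ is a Gaussian vector with covariance at most $K^2\,\mathrm{Id}$, $F$ is
$C^1$ and $2\le Q<\infty$, then
\begin{equation}\label{eq:poincare}
\|F(\zeta)-\EE F(\zeta)\|_{L^Q}\le C_QK\,\big\||\nabla F(\zeta)|\big\|_{L^Q}.
\end{equation}

\section{Transition kernels on dyadic intervals}\label{sec:kernels}

\subsection{Scales and effective diffusivity}\label{sec:scales}

Since $d\ge3$ and $H<1/2$, we can fix $p\ge2$ with $1<d/p<1/2H$. For $\beta\in\RR$
put $\delta=1-H+\beta H$. We call $\beta$ \emph{admissible} if $\beta\ne-1/2H$ and
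\begin{equation}\label{eq:adm}
\beta+d/p<0,\qquad 2\delta+H(1+d/p)>1,\qquad 3\delta+2H>1 .
\end{equation}
These inequalities hold at $\beta=-1/2H$, where $\delta=1/2-H$. Hence all other
$\beta$ close enough to $-1/2H$ are admissible. They imply $\beta<-1$, $\delta>0$
and $2\delta+H>1/2$.

Fix an admissible $\beta$ and numbers $\theta\ge0$, $\iota>0$ with
$\theta+\iota<\delta$. Let $\sigma$ be a rapidly decreasing symbol and
$\lambda=\|\sigma\|_\beta$. We study~\eqref{eq:ode} with drift $b_\sigma$ on $[0,T]$
in two cases, a renormalised one and an unrenormalised one.
\begin{itemize}
\item[(R)] $\beta<-1/2H$, $\sigma$ is isotropic, $\DD=\DD(\sigma)\ge1$, and
$\tau_*:=\DD^{-1/(1-2H)}\le T\le\DD^{-1}$.
\item[(U)] $\beta>-1/2H$ and $\tau_*=T=1$.
\end{itemize}
Note that $2\delta+2H<1$ in (R) and $2\delta+2H>1$ in (U). We assume
\[ \fg:=\lambda\tau_*^\theta\le\fg_0, \]
where the constant $\fg_0$ is arbitrary in (U) and will be chosen small in (R).
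Set
\begin{gather*}
\tau_n=2^{-n}T,\qquad \bar\tau_n=\tau_n\wedge\tau_*,\qquad \ell_n=\tau_n^H,\qquad
\vartheta_n=\lambda\bar\tau_n^{\delta},\\
L(t)=(t\wedge\tau_*)^{H-1/2}\,t^{1/2},\qquad L_n=L(\tau_n).
\end{gather*}
The length $L_n$ is the expected displacement in time $\tau_n$, and $\vartheta_n$
is the strength of the drift at that scale. In (R) we have
$L(t)^2=\max(t^{2H},\DD t)$. For $s\le t$,
\begin{equation}\label{eq:L}
(t/s)^H\le\frac{L(t)}{L(s)}\le(t/s)^{1/2},\qquad \ell_n\le L_n\le1,\qquad
\lambda\tau_nL_n^{\beta}\le\vartheta_nL_n .
\end{equation}
The last bound holds because
$\tau_nL_n^{\beta-1}=\bar\tau_n^\delta(\tau_n/\bar\tau_n)^{(\beta+1)/2}$.

To make all recursions finite we discretise. Let $N$ be large and let $b_N$ be the
field with symbol $\sigma\mathbf 1_{|q|\le1/L_N}$. Until Section~\ref{sec:limits},
$X$ denotes the Euler scheme
\[ X_0=x,\qquad X_s=X_t+(s-t)b_N(X_t)+B_s-B_t,\quad t\in\tau_N\ZZ,\
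s\in[t,t+\tau_N]. \]
Almost surely $b_N\to b_\sigma$ in $C^1$. So the scheme converges to the solution
of~\eqref{eq:ode} as $N\to\infty$, uniformly in time and in $x$. A dyadic interval
of \emph{level} $n\le N$ is an interval $[j\tau_n,(j+1)\tau_n]\subset[0,T]$. Unless
stated otherwise, $I$ has level $n$ and $J$ has level $m$. \emph{Implicit constants
never depend on $\sigma$, $T$, $N$ or the intervals.}

In (U) we put $D=0$. In (R) we define $D\ge0$ by
\begin{equation}\label{eq:D}
D=\frac1d\sum_{0<|q|\le1/L_N}|\sigma(q)|^2\,\tau_N\sum_{t\in\tau_N\ZZ}
e^{-|q|^2(|t|^{2H}+D|t|)/2}.
\end{equation}

\begin{lemma}\label{lem:D}
In case (R), equation~\eqref{eq:D} has a unique solution, and
$\limsup_{N\to\infty}|D/\DD-1|\lesssim\fg^2$.
\end{lemma}

\begin{proof}
The right hand side is continuous and nonincreasing in $D$, which gives existence
and uniqueness. Replacing the Riemann sum by an integral and removing the
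truncation changes it by $o(1)$, uniformly in $D$. Hence $D\le\DD+o(1)$. Using
$1-e^{-y}\le1\wedge y$ we then get
\[ \limsup_N|\DD-D|\lesssim\lambda^2\sum_{q\neq0}|q|^{-2\beta-d-1/H}
\min\big(1,\DD|q|^{2-1/H}\big). \]
Split the sum at $|q|=\tau_*^{-H}$. Since $1-1/H<\beta<-1/2H$, both parts are
$\lesssim\lambda^2\tau_*^{2\beta H+1}=\DD\lambda^2\tau_*^{2\delta}\le\DD\fg^2$.
\end{proof}

In (R) we take $\fg_0$ small and $N$ large, so that $\DD/2\le D\le2\DD$. In both
cases we then have, for $N$ large enough,
\begin{equation}\label{eq:Nlarge}
L_n^2\asymp\ell_n^2+D\tau_n,\qquad D\tau_N\le\vartheta_N^2L_N^2 .
\end{equation}
In (R) the second bound uses $\vartheta_N^2L_N^2=\lambda^2\tau_N^{2\delta+2H}$ and
$2\delta+2H<1$.

\subsection{Decomposition of the fractional Brownian motion}

Let $\zeta_\circ=B_T/\ell_0$, and let $\ell_n\zeta_I$ be the midpoint displacement of
$B$ on $I$.

\begin{lemma}\label{lem:fbm}
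There is $c_0=c_0(H)>0$ such that, on a suitable probability space,
\[ \zeta_I=z_I+c_0\cN_I,\qquad z_I=z_I'+c_0\cN'_I \]
for all indices, including $\circ$. Here $z'$, $(\cN_I)$, $(\cN'_I)$ and $\xi$ are
independent, and $z'$ is a centred Gaussian sequence whose covariance is bounded on
$\ell^2$ by a constant depending only on $H$.
\end{lemma}

\begin{proof}
By scaling we take $T=1$, and we consider one component. A finite sum
$y_\circ\zeta_\circ+\sum y_I\zeta_I$ equals $\int\varphi\,\dd B$, where
$\varphi=y_\circ\mathbf 1_{[0,1]}+\frac12\sum y_I|I|^{1/2-H}h_I$ and $h_I$ is the
$L^2$-normalised Haar function. Its variance is a constant multiple of
$\|\varphi\|^2_{\dot H^s(\RR)}$ with $s=1/2-H\in(0,1/2)$. By the Sobolev inequality
this is comparable to $\|\varphi\|_{H^s(\RR)}^2$, as $\varphi$ is supported in $[0,1]$.
For such $s$ one has~\cite[Chapter~2]{Triebel}
\[ \Big\|c_\circ\mathbf 1_{[0,1]}+\sum c_Ih_I\Big\|^2_{H^s(\RR)}\asymp
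c_\circ^2+\sum|I|^{-2s}c_I^2 . \]
So the covariance of $\zeta$ lies between $2c_0^2\,\mathrm{Id}$ and $C\,\mathrm{Id}$
for some $c_0,C>0$. Take $z'$ with covariance
$\mathrm{Cov}(\zeta)-2c_0^2\,\mathrm{Id}$.
\end{proof}

Given $z$, the variable $B_T$ and the midpoint displacements of $B$ are
independent. We call their densities $G_\circ$ and $G_I$. Thus $G_I$ is Gaussian with
mean $\ell_nz_I$ and covariance $c_0^2\ell_n^2\,\mathrm{Id}$. The same independence
holds for the \emph{reference path} $B+\sqrt DW$, with $W$ independent of everything
else. Its midpoint displacement on $I$ has the Gaussian density $\tilde G_I$ with mean
$\ell_nz_I$ and covariance
$(c_0^2\ell_n^2+D\tau_n/4)\,\mathrm{Id}\asymp L_n^2\,\mathrm{Id}$.

\subsection{Definition of the kernels}

We shall test the dynamics against functions of the final position $y$ and of the
increment $a$ of the noise. Smoothness is required only in $a$.

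\begin{definition}
A \emph{test function} is a continuous $\Psi:\RR^d\times\mathbb C^d\to\mathbb C$, entire
in its second variable, such that for all $\kappa\ge0$
\[ \|\Psi\|_{n,\kappa}=\int_{\RR^d}\sup_{y\in\RR^d}\ \sup_{v\in\mathbb C^d,\,|v|\le\kappa\ell_n}
|\Psi(y,a+v)|\,e^{\kappa|a|/\ell_n}\,\dd a<\infty . \]
A \emph{kernel} $\mu$ is a family of linear forms $\mu(x)$, $x\in\RR^d$, on test
functions. We set
$\|\mu\|_{n,\kappa}=\sup_{x,\Psi}|\mu(x)[\Psi]|/\|\Psi\|_{n,\kappa}$, and we compose
kernels by
\[ (\mu*_I\mu')(x)[\Psi]=\mu(x)\Big[(y',a')\mapsto\mu'(y')\big[(y,a'')\mapsto
G_I\big(\tfrac{a'-a''}2\big)\Psi(y,a'+a'')\big]\Big]. \]
\end{definition}

All kernels below are finite sums of explicit integrals of $\Psi$ and of its
$a$-derivatives, and they are continuous in $x$. By dominated convergence, the inner
expression in the composition is then again a test function.

\begin{lemma}\label{lem:comp}
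We have $\|\mu*_I\mu'\|_{n,0}\le\|\mu\|_{n+1,0}\|\mu'\|_{n+1,0}$. If
$\kappa+\kappa'\le2^H$, then
\[ \|\mu*_I\mu'\|_{n,1}\le\Gamma_I\,\|\mu\|_{n+1,\kappa}\|\mu'\|_{n+1,\kappa'},\qquad
\Gamma_I=C_0e^{2|z_I|}. \]
Also $\|G_\circ\|_{0,1}\le\Gamma_\circ$. Any product of $j$ factors $2\Gamma_I$ with
distinct indices has $L^4$ norm at most $C_1^j$. The constants $C_0,C_1$ depend only on
$d$ and $H$.
\end{lemma}

\begin{proof}
Apply the definition of the norm twice and substitute $a'=a/2+\chi$, $a''=a/2-\chi$,
which has Jacobian one. The first bound follows from $\int G_I=1$. For the second, the
two complex shifts have total size at most $(\kappa+\kappa')\ell_{n+1}\le\ell_n$. Since
$2^{2H}\le2$, we also have
$(\kappa|a'|+\kappa'|a''|)/\ell_{n+1}\le(|a|+2|\chi|)/\ell_n$. The constant is therefore at
most
\[ \int\sup_{|v|\le\ell_n}|G_I(\chi+v)|e^{2|\chi|/\ell_n}\dd\chi\le C_0e^{2|z_I|}. \]
The same computation bounds $G_\circ$. Finally, $\exp(8\sum|z_I|)$ is at most a sum of
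$2^{dj}$ exponentials of centred Gaussian variables of variance $O(j)$.
\end{proof}

Fix $\xi$ and $z$. Run the Euler scheme on $I$ from $x$, with a noise that has
increment $a$ and independent midpoint displacements of densities $G_K$, $K\subset I$.
Let $X^{x,a}$ be the final position, and define
\[ \nu_I(x)[\Psi]=\int_{\RR^d}\EE\big[\Psi(X^{x,a},a)\mid\xi,z\big]\,\dd a . \]
The substitution used in the last proof gives
\begin{equation}\label{eq:rec}
\nu_I=\nu_{I_-}*_I\nu_{I_+}\quad(n<N),\qquad\|\nu_I\|_{n,0}\le1 .
\end{equation}
At level $N$ we have $\nu_I(x)[\Psi]=\int\Psi(x+u,u-\tau_Nb_N(x))\,\dd u$.

\subsection{The renormalised expansion}

Let $f=(f^r)_{r\in\mathbb N^d}$ be a finite family of smooth functions on
$\TT^d\times\RR^d$, bounded together with their derivatives. It defines the kernel
\[ [f]_n(x)[\Psi]=\sum_r\frac1{r!}\int f^r(x,u)\,
\big((-\partial_a)^r\mathsf H_n\Psi\big)(x+u,u)\,\dd u, \]
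where $\mathsf H_n\Psi(y,a)=\EE\,\Psi(y,a+\sqrt{D\tau_n}\cN)$. Let $\mathbf 1$ be the
family with $f^0=1$ and no other entry. Then $[\mathbf 1]_n$ is the kernel of the
reference dynamics $y=x+a+\sqrt{D\tau_n}\cN$, and $\|[\mathbf 1]_n\|_{n,0}\le1$.

The sum and the difference of two independent Gaussian vectors with the same law are
independent. Hence applying $\mathsf H_{n+1}$ in both $a'$ and $a''$ to
$G_I(\frac{a'-a''}2)\Psi(y,a'+a'')$ gives
$\tilde G_I(\frac{a'-a''}2)\,\mathsf H_n\Psi(y,a'+a'')$. By the Leibniz rule,
\begin{equation}\label{eq:star}
[f]_{n+1}*_I[\tilde f]_{n+1}=[f\star_I\tilde f]_n,\qquad
(f\star_I\tilde f)^r=\sum_{r'+r''\ge r}c^r_{r',r''}\,
\mathcal B_I^{r'+r''-r}(f^{r'},\tilde f^{r''}).
\end{equation}
Here
\[ \mathcal B^j_I(F,\tilde F)(x,u)=\int\partial^j\tilde G_I(\chi)\,
F\big(x,\tfrac u2+\chi\big)\,\tilde F\big(x+\tfrac u2+\chi,\tfrac u2-\chi\big)\,\dd\chi , \]
and the $c^r_{r',r''}$ are universal constants, equal to $\binom r{r'}$ when
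$r'+r''=r$. No derivative falls on $f$ or $\tilde f$.

We define families $f^k_I=(f^{k,r}_I)_{|r|\le k}$, $k\ge0$, by
\begin{equation}\label{eq:f}
\begin{aligned}
f_I^{k,r}(x,u)&=\mathbf 1_{|r|=k}\,\EE_\cN\big(\tau_Nb_N(x)+i\sqrt{D\tau_N}\,\cN\big)^r
&&\text{if }n=N,\\
f^k_I&=\sum_{k'+k''=k}f^{k'}_{I_-}\star_If^{k''}_{I_+}&&\text{if }n<N,
\end{aligned}
\end{equation}
and we put $\nu^k_I=[f^k_I]_n$. Thus $f^0_I=\mathbf 1$. The imaginary Gaussian is a
counterterm, which removes the Brownian motion that was added to the reference path. The
$f_I^{k,r}$ are real polynomials in finitely many modes of $\xi$, and they depend on $z$
only through $(z_K)_{K\subset I}$.

Let $\mathbf E^{x,u}_I$ denote the expectation, at fixed $(\xi,z)$, over a path $Y$ on the
grid $I\cap\tau_N\ZZ$. The path starts at $x$, has increment $Y_I=u$, and has independent
midpoint displacements $\chi_K$ of densities $\tilde G_K$. Put
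$\Theta_I=\tau_N\sum_tb_N(Y_t)$, where $t$ runs over the grid points other than the right
endpoint of $I$. This is a discrete version of the averaged field of~\cite{CG}.

\begin{lemma}\label{lem:alg}
Let $k\ge1$.
\begin{enumerate}[i.]
\item If $|r|=k$, then
$f^{k,r}_I(x,u)=\mathbf E_I^{x,u}\EE_\cN(\Theta_I+i\sqrt{D\tau_n}\cN)^r$.
\item $\sum_r\partial_u^rf_I^{k,r}/r!=0$.
\item $\EE_\xi f_I^{k,r}(x,u)$ does not depend on $x$, and $\EE f^{k,r}_I(0,0)=0$ if $|r|$
is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction from level $N$.

For $|r|=k$, the only terms in~\eqref{eq:star} have $r'+r''=r$, $|r'|=k'$ and $|r''|=k''$.
So (i) follows from the binomial formula.

For a family $f$, the function $\sum_r\partial^r_uf^r/r!$ equals a constant $c$ if and only
if $[f]_n(x)[\Psi]=c\int\Psi$ for all $\Psi$ independent of $y$. For the converse
implication, test against the translates of a Gaussian. Under $*_I$ these constants
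multiply. At level $N$ they equal $1$ for $k=0$ and $0$ for $k\ge1$. This proves (ii).

The first claim in (iii) is the stationarity of $b_N$. Replacing $(b_N,z)$ by
$(-b_N(-\,\cdot),-z)$ preserves the law, because $\sigma$ is even. By~\eqref{eq:star}
and~\eqref{eq:f}, it turns $f_I^{k,r}(x,u)$ into $(-1)^{|r|}f_I^{k,r}(-x,-u)$.
\end{proof}

\section{Averaging along the reference path}\label{sec:avg}

For a function $F$ on $\TT^d\times\RR^d$ and an exponent $\ww\ge0$ let
\[ |F|_n=\sup_u\frac{\|F(\cdot,u)\|_{L^\infty}}{\langle u/L_n\rangle^{\ww}},\qquad
|F|'_n=\sup_{\|h\|_{L^2}\le1}\ \sup_u
\frac{\|\partial_hF(\cdot,u)\|_{L^p(\TT^d)}}{\langle u/L_n\rangle^{\ww}} . \]
In the second norm $F$ is a polynomial in $\xi$, and $\partial_h$ is its derivative with
respect to $\xi$ in the direction $h$. For a random variable $A$ we write
\[ A\prec_m y\quad\text{if}\quad\|A\|_{L^Q}\le C_{Q,\eta}\,\bar\tau_m^{-\eta}\,y
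\quad\text{for all }Q<\infty,\ \eta>0. \]
A bound on $|F|_n$ or $|F|_n'$ is understood to hold for some $\ww$ which depends only on
the order $k$ under consideration. The aim of this section is the following estimate.

\begin{proposition}\label{prop:main}
For all $k\ge1$ and $|r|\le k$,
\begin{equation}\label{eq:bounds}
|f^{k,r}_I|_n\prec_n\vartheta_n^kL_n^{|r|},\qquad
|f^{k,r}_I|'_n\prec_n\vartheta_n^kL_n^{|r|+d/p}.
\end{equation}
\end{proposition}

\subsection{Averaging lemmas}

For $J\subset I$ define the averaging operator
\[ \cA_{I,J}F(x,u)=\mathbf E^{x,u}_IF(Y_{\inf J},Y_J). \]
We have $\cA_{I,K}\cA_{K,J}=\cA_{I,J}$, $\cA_{I,I_-}F=\mathcal B^0_I(F,1)$ and
$\cA_{I,I_+}F=\mathcal B^0_I(1,F)$. These operators commute with $\partial_h$ and
$\EE_\xi$.

\begin{lemma}\label{lem:avg}
\begin{enumerate}[i.]
\item There are variables $\mathcal Z_J$, bounded in every $L^Q$, such that
$|\cA_{I,J}F|_n\lesssim\mathcal Z_J^\ww|F|_m$ and
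$|\cA_{I,J}F|'_n\lesssim\mathcal Z_J^\ww|F|'_m$, with the same $\ww$ on both sides.
\item With exponent $2\ww$ on the left and $\ww$ on the right,
\begin{align*}
|\mathcal B^j_I(F,\tilde F)|_n&\lesssim\langle z_I\rangle^{2\ww}L_n^{-|j|}\,|F|_{n+1}|\tilde F|_{n+1},\\
|\mathcal B^j_I(F,\tilde F)|'_n&\lesssim\langle z_I\rangle^{2\ww}L_n^{-|j|}
\big(|F|'_{n+1}|\tilde F|_{n+1}+|F|_{n+1}|\tilde F|'_{n+1}\big).
\end{align*}
\item Let $m\ge n$ and suppose that
$|F(x,u)|+L_m|\nabla F(x,u)|\prec_my\,\langle u/L_n\rangle^\ww$, uniformly in $(x,u)$. Then
$|F|_n\prec_my$, with exponent $\ww+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The increments of $Y$ are given by
\begin{equation}\label{eq:incr}
Y_J=2^{n-m}u+\sum_{J\subsetneq K\subset I}\pm\,2\,\frac{|J|}{|K|}\,\chi_K ,
\end{equation}
with the sign $+$ if $J\subset K_-$ and $-$ otherwise. By~\eqref{eq:L} it follows that
$\mathbf E^{x,u}_I\langle Y_J/L_m\rangle^\ww\lesssim\mathcal Z_J^\ww\langle u/L_n\rangle^\ww$,
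where $\mathcal Z_J=1+\sum_{K\supsetneq J}(|J|/|K|)^{1/2}|z_K|$. The law of $Y-x$ does not
depend on $x$. So Minkowski's inequality and the translation invariance of $L^p(\TT^d)$
give (i).

The same argument gives (ii), since
$\int|\partial^j\tilde G_I|\langle\chi/L_n\rangle^{2\ww}\dd\chi\lesssim
L_n^{-|j|}\langle z_I\rangle^{2\ww}$.

For (iii), take $Q>2d$ and apply Morrey's inequality on cubes of side $L_m$:
\[ |F|_n^Q\lesssim L_m^{-2d}\iint\big(|F|+L_m|\nabla F|\big)^Q
\langle u/L_n\rangle^{-(\ww+1)Q}\,\dd x\,\dd u . \]
Take expectations and use $L_m^{-2d}\le\bar\tau_m^{-d}$. The claim follows because $Q$ can
be taken arbitrarily large.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $0\le\mu\le j/2$ and $k\delta+jH>\mu$. If $A_m\prec_m2^{\mu(m-n)}\vartheta_m^kL_m^j$
for $n\le m\le N$, then $\sum_mA_m\prec_n\vartheta_n^kL_n^j$.
\end{lemma}

\begin{proof}
We have
\[ 2^{\mu(m-n)}\vartheta_m^kL_m^j
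=\lambda^k\tau_n^\mu\,\bar\tau_m^{k\delta+jH-\mu}(\tau_m/\bar\tau_m)^{j/2-\mu}. \]
This is nonincreasing in $m$, and it decreases geometrically once $\tau_m\le\tau_*$. The
same holds after multiplication by $\bar\tau_m^{-\eta}$ with $\eta$ small. There are at
most $1+\log_2(1/\bar\tau_n)$ levels $m\ge n$ with $\tau_m>\tau_*$, and this factor is
absorbed by $\prec_n$.
\end{proof}

Given $n$, we split the frequencies into the blocks $\mathcal R_n=\{0<|q|\le1/L_n\}$ and
$\mathcal R_m=\{1/L_{m-1}<|q|\le1/L_m\}$, $n<m\le N$. The lower bound on $L(t)/L(s)$
in~\eqref{eq:L} gives, for fixed $c>0$ and $j=0,1$,
\begin{equation}\label{eq:time}
\begin{aligned}
\tau_N\sum_{t\in\tau_N\ZZ}|t|^je^{-c|q|^2L(|t|)^2}&\lesssim\tau_m^{1+j}
&&(q\in\mathcal R_m,\ m>n),\\
\tau_N\sum_{t\in\tau_N\ZZ}e^{-c|q|^2L(|t|)^2}&\lesssim\tau_n(|q|L_n)^{-1/H}
&&(q\in\mathcal R_n).
\end{aligned}
\end{equation}

\subsection{The first order}

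\begin{proof}[Proof of Proposition~\ref{prop:main} for $k=1$]
By Lemma~\ref{lem:alg}(i), the vector $(f_I^{1,r})_{|r|=1}$ equals $\sum_{m\ge n}F_m$, where
\[ F_m(x,u)=\sum_{q\in\mathcal R_m}\mathfrak m(q,u)\,\sigma(q)\hat\xi_q\,e^{iq\cdot x},\qquad
\mathfrak m(q,u)=\tau_N\sum_t\mathbf E_I^{0,u}e^{iq\cdot Y_t}. \]
By Lemma~\ref{lem:alg}(ii), $f_I^{1,0}=-\sum_m\mathrm{div}_uF_m$.

The vector $Y_t$ is Gaussian. Its mean is affine in $u$ with slope in $[0,1]$, and its
covariance is a scalar matrix independent of $u$. Suppose that $t$ is at distance
$\Delta>0$ from the nearest endpoint of $I$. Choose $K\subset I$ containing this endpoint
with $|K|/4<\Delta\le|K|/2$. Then $\chi_K$ enters $Y_t$ with a coefficient larger than
$1/2$, so the variance is $\gtrsim L(\Delta)^2$. Using~\eqref{eq:time} for $m>n$ and the
trivial bound for $m=n$, we get $|\partial^j_u\mathfrak m(q,u)|\lesssim\tau_mL_m^{-|j|}$ on
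$\mathcal R_m$.

Let $p_1\in\{p,\infty\}$ and $1/p_2=1/2-1/p_1$. Recall that $\beta+d/p_1<0$. For
$\|h\|_{L^2}\le1$, the Hausdorff--Young and H\"older inequalities and~\eqref{eq:L} give
\begin{align*}
L_m^{|j|}\|\partial_h\partial^j_{x,u}F_m(\cdot,u)\|_{L^{p_1}}
&\lesssim\lambda\tau_m\big\||q|^{-\beta-d/2}\big\|_{\ell^{p_2}(\mathcal R_m)}\\
&\lesssim\lambda\tau_mL_m^{\beta+d/p_1}\le\vartheta_mL_m^{1+d/p_1}.
\end{align*}
For $p_1=p$, we sum over $m$ by Lemma~\ref{lem:sum} with $\mu=0$ and obtain the second bound
in~\eqref{eq:bounds}.

For $p_1=\infty$, the estimate bounds the standard deviation of $\partial^jF_m(x,u)$, which
is a centred Gaussian given $z$. Lemma~\ref{lem:avg}(iii) then yields
$|F_m|_n+L_m|\mathrm{div}_uF_m|_n\prec_m\vartheta_mL_m$. Summing over $m$ gives the first
bound.
\end{proof}

\subsection{Higher orders}

\begin{proof}[Proof of Proposition~\ref{prop:main} for $k\ge2$]
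We use induction, upwards in $k$ and, for fixed $k$, downwards in $|r|$. Fix $(k,r)$ and
write $f_I=f_I^{k,r}$. Define sources by $S_I=f_I$ at level $N$ and, for $n<N$, by
\begin{equation}\label{eq:source}
f_I=\begin{cases}\cA_{I,I_-}f_{I_-}+\cA_{I,I_+}f_{I_+}+S_I&\text{if }r\ne0,\\
\cA_{I,I_+}f_{I_+}+S_I&\text{if }r=0.\end{cases}
\end{equation}
When $r=0$, Lemma~\ref{lem:alg}(ii) and an integration by parts give
\[ \cA_{I,I_-}f_{I_-}=-\sum_{r'\ne0}\frac{(-1)^{|r'|}}{r'!}\,
\mathcal B_I^{r'}(f^{k,r'}_{I_-},1). \]
So for every $r$ and $n<N$, the source $S_I$ is a linear combination of terms
$\mathcal B_I^{r'+r''-r}(f^{k',r'}_{I_-},f^{k'',r''}_{I_+})$ with $k'+k''=k$. Each factor
either equals $1$ or is covered by the induction hypothesis. By Lemma~\ref{lem:avg}(ii),
\begin{equation}\label{eq:S}
|S_J|_m\prec_m\vartheta_m^kL_m^{|r|},\qquad|S_J|'_m\prec_m\vartheta_m^kL_m^{|r|+d/p}.
\end{equation}
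At level $N$ the same bounds follow from~\eqref{eq:f}, the case $k=1$
and~\eqref{eq:Nlarge}.

\medskip\noindent\emph{Step 1: the terms which can be summed directly.}
If $r=0$, then $f_I=\sum_J\cA_{I,J}S_J$, where $J\subset I$ runs over the intervals
containing the right endpoint of $I$. There is one at each level. So both bounds
in~\eqref{eq:bounds} follow from Lemma~\ref{lem:avg}(i) and Lemma~\ref{lem:sum} with
$\mu=0$.

If $r\neq0$, then
\begin{equation}\label{eq:duhamel}
f_I=\sum_{J\subset I}\cA_{I,J}S_J ,
\end{equation}
with $2^{m-n}$ terms at level $m$. We apply Lemma~\ref{lem:sum} with $\mu=1$. Since
$|r|+d/p>2$ and $2\delta+H(1+d/p)>1$, this proves the bound on $|f_I|_n'$ for every
$r\ne0$. It also proves the bound on $|f_I|_n$ when $|r|\ge2$ and $k\delta+2H>1$. The last
inequality holds for $k\ge3$, and in case (U) also for $k=2$.

It remains to bound $|f_I|_n$ when $|r|=1$, and when $k=|r|=2$ in case (R).

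\medskip\noindent\emph{Step 2: fluctuations in $\xi$.}
We claim that
\begin{equation}\label{eq:step2}
|f_I-\EE_\xi f_I|_n\prec_n\vartheta_n^kL_n^{|r|}.
\end{equation}
Call $J\subset I$ \emph{extreme} if it shares an endpoint with $I$. We
iterate~\eqref{eq:source} on extreme intervals only. This gives
\[ f_I=\sum_{J\text{ extreme}}\cA_{I,J}S_J+\sum_K\cA_{I,\hat K}\,\cA_{\hat K,K}f_K , \]
where $K$ runs over the non-extreme children of extreme intervals, and $\hat K$ is the
grandparent of $K$. Each sum has at most two terms per level. The first sum and its
$\EE_\xi$-expectation are controlled by~\eqref{eq:S}.

Let $K$ have level $m$. It is one of the two middle quarters of $\hat K$. Let $\chi$ and
$\chi'$ be the midpoint displacements on $\hat K$ and on the parent of $K$. Under
$\mathbf E^{x,u}_{\hat K}$, the pair $(Y_{\inf K}-x,Y_K)$ equals
\[ \big(\tfrac u4+\tfrac\chi2+\chi',\ \tfrac u4+\tfrac\chi2-\chi'\big)\quad\text{or}\quad
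\big(\tfrac u2+\chi,\ \tfrac u4-\tfrac\chi2+\chi'\big). \]
In both cases it has a Gaussian density on $\RR^{2d}$ with covariance
$\asymp L_m^2\,\mathrm{Id}$. Derivatives of $\Phi=\cA_{\hat K,K}f_K$ in $(x,u)$ can be put on
this density. We apply H\"older's inequality in the first variable and use $L_m\le1$. For
$\|h\|_{L^2}\le1$ and $|j|\le1$ we obtain
\[ L_m^{|j|}\,|\partial_h\partial^j_{x,u}\Phi(x,u)|\lesssim
L_m^{-d/p}\,\mathcal Z_K^\ww\,\langle u/L_m\rangle^\ww\,|f_K|'_m . \]
The norm $|f_K|_m'$ was bounded in Step 1. Apply~\eqref{eq:poincare} in $\xi$ at fixed $z$,
and then Lemma~\ref{lem:avg}(iii). This gives
$|\Phi-\EE_\xi\Phi|_{m-2}\prec_m\vartheta_m^kL_m^{|r|}$. Now~\eqref{eq:step2} follows from
Lemma~\ref{lem:avg}(i) and Lemma~\ref{lem:sum} with $\mu=0$.

\medskip\noindent\emph{Step 3: fluctuations in $z$.}
We claim that
\begin{equation}\label{eq:step3}
|\EE_\xi f_I-\EE f_I(0,0)|_n\prec_n\vartheta_n^kL_n^{|r|}.
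\end{equation}
By~\eqref{eq:duhamel}, $\EE_\xi f_I=\sum_{m\ge n}\Sigma_m$, where $\Sigma_m(u)$ is the sum of
$\cA_{I,J}\EE_\xi S_J$ over the intervals $J\subset I$ of level $m$. Put
$y_m=\vartheta_m^kL_m^{|r|}$. Lemma~\ref{lem:sum} applies with $\mu=1/2$, since $|r|\ge1$ and
$2\delta+H>1/2$. So it suffices to show that
\begin{equation}\label{eq:Sigma}
|\Sigma_m-\EE\Sigma_m(0)|_n\prec_m2^{(m-n)/2}y_m .
\end{equation}
For $m=n$ this follows from~\eqref{eq:S}. For $m>n$, let $P$ run over the subintervals of
$I$ of level $m-1$, and write
\[ \Sigma_m=\sum_P\cA_{I,P}F_P,\qquad
F_P=\cA_{P,P_-}\EE_\xi S_{P_-}+\cA_{P,P_+}\EE_\xi S_{P_+}. \]
The function $F_P$ depends only on $u$ and on $(z_K)_{K\subset P}$. In each of its two terms
a derivative in $u$ can be moved to $\tilde G_P$. Hence
$|F_P|_m+L_m|\nabla F_P|_m\prec_my_m$.

By~\eqref{eq:incr}, $\nabla\Sigma_m$ is the arithmetic mean of the functions
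$\cA_{I,P}\nabla F_P$. Increasing $\ww$ by one, we deduce
\[ |\Sigma_m-\Sigma_m(0)|_n\prec_m(L_n/L_m)\,y_m\le2^{(m-n)/2}y_m . \]

Next, $\Sigma_m(0)$ is the conditional expectation given $z$ of $V=\sum_PF_P(Y_P)$, where $Y$
is taken with $u=0$. It is therefore enough to prove
$V-\EE V\prec_m2^{(m-n)/2}y_m$. Let $\EE'$ denote integration in those variables $\cN'_K$ of
Lemma~\ref{lem:fbm} for which $K$ has level at least $m-1$. The $Y_P$ do not depend on them.
Given all the other variables, the terms $F_P(Y_P)-\EE'F_P(Y_P)$ are independent and centred.
The Marcinkiewicz--Zygmund inequality gives $V-\EE'V\prec_m2^{(m-n)/2}y_m$.

Finally, $\EE'V$ is a smooth function of the Gaussian vector with blocks
$(Y_P/L_m,(z'_K)_{K\subset P})$. This vector has bounded covariance. Indeed,
\eqref{eq:incr}, the orthogonality of the Haar functions and~\eqref{eq:L} give
\[ \sum_P\frac{|Y_P|^2}{L_{m-1}^2}
=4\sum_{K\subset I,\ |K|>\tau_{m-1}}\frac{\tau_{m-1}}{|K|}\frac{|\chi_K|^2}{L_{m-1}^2}
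\le4\sum_{K}\frac{|\chi_K|^2}{L(|K|)^2}. \]
So $(Y_P/L_m)_P$ is the image, under a linear map of bounded norm, of the vector
$(\chi_K/L(|K|))_K$, whose covariance is bounded. By Gaussian integration by parts in $\cN'$
and Bessel's inequality, the block $P$ of the gradient of $\EE'V$ has Euclidean norm at most
\[ L_m\,\EE'|\nabla F_P(Y_P)|+c_0^{-1}\big(\EE'|F_P(Y_P)|^2\big)^{1/2}\prec_my_m . \]
There are $2^{m-1-n}$ blocks, so~\eqref{eq:poincare} yields
$\EE'V-\EE V\prec_m2^{(m-n)/2}y_m$. This proves~\eqref{eq:Sigma}.

\medskip\noindent\emph{Step 4: the expectation.}
By Steps 2 and 3,
\begin{equation}\label{eq:conc}
|f_I-\EE f_I(0,0)|_n\prec_n\vartheta_n^kL_n^{|r|}.
\end{equation}
If $|r|=1$, then $\EE f_I(0,0)=0$ by Lemma~\ref{lem:alg}(iii), and we are done.

Let $k=|r|=2$ in case (R). Let $U$ be the increment of $B+\sqrt DW$ over $I$. All moments of
$U/L_n$ are bounded. By~\eqref{eq:conc} it therefore suffices to prove
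$|\EE f_I(0,U)|\lesssim\vartheta_n^2L_n^2$.

Given $z$ and $U$, the increments of $B+\sqrt DW$ on $I$ have the law used to define
$\mathbf E_I^{0,U}$. By Lemma~\ref{lem:alg}(i) and isotropy, $\EE f_I(0,U)$ vanishes if $r$
involves two different coordinates. Otherwise it equals
\[ \frac1d\sum_{0<|q|\le1/L_N}|\sigma(q)|^2\,\tau_N\sum_{t\in\tau_N\ZZ}(\tau_n-|t|)_+\,
e^{-|q|^2(|t|^{2H}+D|t|)/2}-D\tau_n . \]
We insert the definition~\eqref{eq:D} of $D$ in the last term and use~\eqref{eq:time}:
\begin{align*}
|\EE f_I(0,U)|&\le\sum_{0<|q|\le1/L_N}|\sigma(q)|^2\,\tau_N\sum_{t\in\tau_N\ZZ}
(|t|\wedge\tau_n)\,e^{-|q|^2L(|t|)^2/4}\\
&\lesssim\lambda^2\tau_n^2L_n^{-1/H}\sum_{q\in\mathcal R_n}|q|^{-2\beta-d-1/H}
+\sum_{m>n}\lambda^2\tau_m^2L_m^{2\beta}.
\end{align*}
Since $\beta<-1/2H$, the first term is $\lesssim\lambda^2\tau_n^2L_n^{2\beta}$.
By~\eqref{eq:L}, the total is
$\lesssim\sum_{m\ge n}\vartheta_m^2L_m^2\lesssim\vartheta_n^2L_n^2$. This completes the
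induction.
\end{proof}

\section{Convergence of the solutions}\label{sec:conv}

\subsection{The remainder of the expansion}

Put $\mathcal M^k_I=\sum_rL_n^{-|r|}|f^{k,r}_I|_n$. We have
$\vartheta_n\le\fg\,\bar\tau_n^{\delta-\theta}$, $\bar\tau_n\le2^{-n}$ and
$\delta-\theta>\iota$. So Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:M}
\|\mathcal M_I^k\|_{L^Q}\lesssim(\fg\,2^{-\iota n})^k .
\end{equation}
For a kernel $\mu$ and an entire function $\phi$ on $\mathbb C^d\times\mathbb C^d$ which is
bounded when the imaginary parts are bounded, let
\[ (\phi\mu)(x)[\Psi]=\mu(x)\big[(y,a)\mapsto\phi(y-x-a,a)\Psi(y,a)\big]. \]
The first argument of $\phi$ is the displacement due to the drift. For $j\in\mathbb N$ and
$\Lambda\ge L_n$ we shall use $\phi_{j,\Lambda}(v,a)=(1-e^{-v\cdot v/\Lambda^2})^j$.

\begin{lemma}\label{lem:norm}
For $\kappa>0$ and $j,k\ge0$ we have
$\|\phi_{j,\Lambda}\nu_I^k\|_{n,\kappa}\lesssim(L_n/\Lambda)^{2j}\mathcal M^k_I$. In particular
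$\|\nu^k_I\|_{n,\kappa}\lesssim\mathcal M^k_I$.
\end{lemma}

\begin{proof}
For $j=0$ it is enough to show that
\[ L_n^{|r|}\int\langle u/L_n\rangle^\ww\sup_y|\partial_a^r\mathsf H_n\Psi(y,u)|\,\dd u
\lesssim\|\Psi\|_{n,\kappa}. \]
If $D\tau_n\le\ell_n^2$, then $L_n\asymp\ell_n$, and we bound $\partial^r_a\Psi$ by Cauchy's
estimate. Otherwise $L_n\asymp\sqrt{D\tau_n}$, and we put the derivatives on the Gaussian
kernel of $\mathsf H_n$. In both cases we conclude with
$\langle(a-\sqrt{D\tau_n}\cN)/L_n\rangle^\ww\lesssim e^{\kappa|a|/\ell_n}\langle\cN\rangle^\ww$.

For $j\ge1$ the same computation evaluates $\phi_{j,\Lambda}$ only at points $v$ with
$|v|\lesssim L_n\langle\cN\rangle$ and $|\mathrm{Im}\,v|\le\kappa\ell_n$. At such points
$|\phi_{j,\Lambda}|\lesssim(L_n\langle\cN\rangle/\Lambda)^{2j}$.
\end{proof}

\begin{proposition}\label{prop:rem}
Let $M$ be an integer with $2^{\iota M}\ge8C_1$. Put $\tilde\nu_I=\sum_{k\le M}\nu_I^k$ and
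$R_I=\nu_I-\tilde\nu_I$. Then
\[ \big\|\,\|R_I\|_{n,1}\big\|_{L^2}\lesssim\fg\,2^{-\iota Mn}. \]
\end{proposition}

\begin{proof}
For $n<N$, equations~\eqref{eq:rec}, \eqref{eq:star} and~\eqref{eq:f} give
\begin{equation}\label{eq:R}
R_I=R_{I_-}*_I\nu_{I_+}+\tilde\nu_{I_-}*_IR_{I_+}+E_I,\qquad
E_I=\sum_{\substack{k',k''\le M\\k'+k''>M}}\nu^{k'}_{I_-}*_I\nu^{k''}_{I_+}.
\end{equation}
At level $N$ put $E_I=R_I$. We first check that
\begin{equation}\label{eq:E}
\big\|\,\|E_J\|_{m,1}\big\|_{L^4}\lesssim\fg\,2^{-\iota Mm}.
\end{equation}
For $m<N$ this follows from Lemma~\ref{lem:comp} with $\kappa=\kappa'=1/2$,
Lemma~\ref{lem:norm} and~\eqref{eq:M}. For $m=N$ consider
\[ s\in[0,1]\ \mapsto\ \int\EE_\cN\Psi\big(x+u,\,u-s\tau_Nb_N(x)
+\sqrt{(1-s^2)D\tau_N}\,\cN\big)\,\dd u . \]
Its value at $s=1$ is $\nu_J(x)[\Psi]$. A derivative in $s$ acts on $\Psi$ as the operator
$-\tau_Nb_N(x)\cdot\nabla_a-sD\tau_N\Delta_a$. Hence its Taylor coefficients at $s=0$ are the
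numbers $\nu^k_J(x)[\Psi]$. Its derivative of order $M+1$ contains between $M+1$ and $2M+2$
derivatives of $\Psi$, each with a factor $\tau_Nb_N(x)$ or $\sqrt{D\tau_N}$. Taylor's formula
and Cauchy's estimate give
\[ \|R_J\|_{N,1}\lesssim A^{M+1}+A^{2M+2},\qquad
A=\big(\tau_N\|b_N\|_\infty+\sqrt{D\tau_N}\big)/\ell_N . \]
We have $L_N=\ell_N$ for large $N$. So $\|A\|_{L^Q}\lesssim\fg2^{-\iota N}$ by~\eqref{eq:M}
and~\eqref{eq:Nlarge}. This proves~\eqref{eq:E}.

Let $\kappa_0=2^H-1$. Let $\Omega_n$ be the event that
$\sum_{1\le k\le M}\|\nu_J^k\|_{m,\kappa_0}\le1$ for all $J$ of level $m\ge n$. On this event
$\|\tilde\nu_J\|_{m,\kappa_0}\le2$. Iterating~\eqref{eq:R} with Lemma~\ref{lem:comp}, we get on
$\Omega_n$
\[ \|R_I\|_{n,1}\le\sum_{J\subset I}\|E_J\|_{m,1}\prod_{J\subsetneq K\subset I}2\Gamma_K . \]
The $L^2$ norm of the right hand side is
$\lesssim\sum_{m\ge n}(2C_1)^{m-n}\fg2^{-\iota Mm}\lesssim\fg2^{-\iota Mn}$. It is essential
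here that $C_1$ does not depend on $M$.

Outside $\Omega_n$ we use $\|R_I\|_{n,1}\le1+\|\tilde\nu_I\|_{n,1}$, which is bounded in $L^4$.
By Markov's inequality and~\eqref{eq:M}, for $Q$ large,
\[ \PP(\Omega_n^c)\lesssim\sum_{m\ge n}2^m(\fg2^{-\iota m})^Q\lesssim(\fg2^{-\iota Mn})^4 . \]
H\"older's inequality concludes the proof.
\end{proof}

\subsection{Comparison of laws}\label{sec:limits}

Write $\psi=X-x-B$. Fix a level $n$. Given kernels $\mu_I$ indexed by the intervals of level
$n$, compose them along the dyadic tree up to $[0,T]$, and apply the result at $x$ to the test
function $G_\circ(a)$. Call the resulting number $\mathcal E_x((\mu_I)_I)$. It is multilinear in
the $\mu_I$. By the conditional independence of the midpoint displacements,
\begin{equation}\label{eq:tree}
\mathcal E_x\big((\phi_I\nu_I)_I\big)=\EE\Big[\prod_I\phi_I(\psi_I,B_I)\,\Big|\,\xi,z\Big].
\end{equation}
The same identity holds with $\nu^0_I$ in place of $\nu_I$ and $\sqrt DW$ in place of $\psi$. If
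$\|\mu_{I'}\|_{n,0}\le1$ for all $I'\ne I$, Lemma~\ref{lem:comp} gives
\begin{equation}\label{eq:one}
\EE\sup_x|\mathcal E_x((\mu_{I'})_{I'})|
\le\EE\Big[\|\mu_I\|_{n,1}\,\Gamma_\circ\prod_{K\supsetneq I}\Gamma_K\Big]
\le C_1^{n+1}\big\|\,\|\mu_I\|_{n,1}\big\|_{L^2}.
\end{equation}

Let $\mathbf Q^\sigma_x$ be the law, given $\xi$, of
$(\psi_{tT}/L_0,B_{tT}/\ell_0)_{t\in[0,1]}$ for the exact solution of~\eqref{eq:ode} with drift
$b_\sigma$. In case (R) we have $L_0=\sqrt{\DD T}$, and in case (U) we have $L_0=1$.

\begin{theorem}\label{th:general}
Fix $\beta$, $\theta$ and $\iota$ as in Section~\ref{sec:scales}.
\begin{enumerate}[i.]
\item Along any sequence of pairs $(\sigma,T)$ in case (R) with $\fg\to0$,
\[ \EE\sup_x\mathsf d\big(\mathbf Q_x^\sigma,\mathrm{Law}(W,B)\big)\to0 . \]
\item Along any sequence of pairs $(\sigma,\sigma')$ in case (U) with $\|\sigma\|_\beta$ bounded
and $\|\sigma-\sigma'\|_\beta\to0$,
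\[ \EE\sup_x\mathsf d\big(\mathbf Q_x^\sigma,\mathbf Q_x^{\sigma'}\big)\to0 . \]
\end{enumerate}
\end{theorem}

\begin{proof}
We prove estimates for the Euler scheme given $(\xi,z)$, uniformly in large $N$. They carry over
to $\mathbf Q_x^\sigma$ by averaging in $z$ and using Fatou's lemma as $N\to\infty$.

\emph{Tightness.} Let $\Lambda=L_02^{-nH/2}$, so that $L_n/\Lambda\le2^{-nH/2}$.
In~\eqref{eq:tree} take $\phi_{j,\Lambda}$ on one interval $I$ and $1$ on the others. Write
$\nu_I=\tilde\nu_I+R_I$. By~\eqref{eq:one}, Lemma~\ref{lem:norm} and
Proposition~\ref{prop:rem},
\[ \EE\sup_x\PP\big(|\psi_I|>L_02^{-nH/2}\mid\xi,z\big)
\lesssim C_1^n\big(2^{-jHn}+2^{-\iota Mn}\big)\lesssim8^{-n} \]
for $j$ large. Sum this over all intervals of level at least $n_0$. The second marginal of
$\mathbf Q^\sigma_x$ is always the law of $B$. Hence for every $\eta>0$ there is a compact set
$\mathcal K$ of paths, independent of $(\sigma,T)$, with
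$\EE\sup_x\mathbf Q^\sigma_x(\mathcal K^c)\le\eta$.

\emph{Characteristic functions.} Let $F$ be the function of the rescaled path given by
$\prod_I\phi_I(\psi_I,B_I)$, where $I$ runs over level $n$ and
\[ \phi_I(v,a)=\exp\big(i\,e_I\cdot v/L_0+i\,e'_I\cdot a/\ell_0\big),\qquad e_I,e'_I\in\RR^d. \]
Multiplication by $\phi_I$ preserves $\|\cdot\|_{n,0}$. It increases $\|\cdot\|_{n,1}$ by a factor
of at most $e^{|e_I|+|e'_I|}$.

In case (R), Lemma~\ref{lem:norm}, \eqref{eq:M} and Proposition~\ref{prop:rem} show that
$\|\nu_I-\nu^0_I\|_{n,1}$ is $O(\fg)$ in $L^2$. Replace $\nu_I$ by $\nu_I^0$ one interval at a
time, using~\eqref{eq:one}. This compares $\mathbf Q^\sigma_x$ with the law of
$(\sqrt{D/\DD}\,W,B)$. Together with Lemma~\ref{lem:D} it gives
\[ \EE\sup_x|\mathbf Q_x^\sigma(F)-\EE F(W,B)|\le C_F\,\fg\to0 . \]

In case (U) we have $D=0$. So $\sigma\mapsto\nu^k_I$ is a homogeneous polynomial of degree $k$ on
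the vector space of rapidly decreasing symbols. By Lemma~\ref{lem:norm} and~\eqref{eq:M}, the
$L^2$ norm of $\|\nu_I^k\|_{n,1}$ is $\lesssim\|\sigma\|_\beta^k$. By polarisation the map is
Lipschitz on bounded sets, uniformly in $N$. The same replacement argument now gives
\[ \EE\sup_x|\mathbf Q_x^\sigma(F)-\mathbf Q^{\sigma'}_x(F)|
\le C_F\,(2C_1)^n\big(2^{-\iota Mn}+\|\sigma-\sigma'\|_\beta\big). \]
The function $F$ has the same form at every finer level, with the same vectors $e_I,e_I'$. So this
bound holds for all large $n$, with $C_F$ independent of $n$. Let first
$\|\sigma-\sigma'\|_\beta\to0$ and then $n\to\infty$. The left hand side tends to zero.

\emph{Conclusion.} By the Arzel\`a--Ascoli and Stone--Weierstrass theorems, there are finitely
many real-valued linear combinations of such functions $F$ which approximate on $\mathcal K$,
within $\eta$, every $1$-Lipschitz function bounded by $1$. After composing them with a polynomial,
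we may assume that they are bounded by $2$ everywhere. The upper limits in (i) and (ii) are
therefore $O(\eta)$, and $\eta$ is arbitrary.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We apply Theorem~\ref{th:general}(i) to $(\sigma_\eps,T_\eps)$. We only have to find an admissible
$\beta<-1/2H$ and $\theta\in[0,\delta)$ for which $\fg\to0$.

If $\alpha=-1/2H$, then $\|\sigma_\eps\|_\beta$ is bounded and $\tau_*\to0$. So any
$\theta\in(0,\delta)$ works.

If $\alpha<-1/2H$, choose an admissible $\beta\in(\alpha,-1/2H)$. Put $g=\eps^c$ with
$c=\alpha-1+1/H$, so that $0<c<1/2H-1$. Then
\begin{equation}\label{eq:g}
\lambda\lesssim g\,\eps^{-\delta/H},\qquad\DD\asymp g^2\eps^{2-1/H},\qquad
\tau_*\asymp g^{-2/(1-2H)}\eps^{1/H}.
\end{equation}
It follows that
\[ \fg=\lambda\tau_*^\delta\,\tau_*^{\theta-\delta}
\lesssim g^{\,1-2\delta/(1-2H)}\,\eps^{-(\delta-\theta)/H}. \]
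Since $2\delta<1-2H$, this tends to zero when $\theta$ is close enough to $\delta$.

For the last assertions take $T_\eps=1/\DD_\eps$. Then $T_\eps\to0$, so $B_{tT_\eps}\to0$ uniformly
in $t\le1$, and $X^\eps_{\cdot/\DD_\eps}-x\Rightarrow W$. Tightness along a sequence would force
$\sup_{t\le T_\eps}|X^\eps_t-x|\to0$ in probability, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weak}]
The symbol $\DD_\eps^{-1/2}\sigma_\eps$ has $\DD=1$. So $\tau_*=T=1$ and $\fg=\lambda$. Choose
$\beta$ as in the previous proof. If $\alpha=-1/2H$, then $\lambda\lesssim\DD_\eps^{-1/2}$. If
$\alpha<-1/2H$, then $\lambda\lesssim\eps^{-\beta-1/2H}$. In both cases $\fg\to0$, and
Theorem~\ref{th:general}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:above}]
Choose an admissible $\beta\in(-1/2H,\alpha)$ and $\theta=0$. Since $\delta>1/2-H$, we can choose
$\iota<\delta$ and $\gamma$ with $1/2<\gamma<H+\iota$. For every mollifier,
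$\|\sigma_\eps-\sigma\|_\beta\to0$. By Theorem~\ref{th:general}(ii), the maps
$x\mapsto\mathbf Q_x^{\sigma_\eps}$ are Cauchy in probability in the complete metric space of
continuous maps from $\TT^d$ to probability measures. The same theorem shows that the limit
$\mathbf Q_x$ does not depend on $\rho$.

For the H\"older regularity, repeat the tightness estimate with $\Lambda=\ell_n$ and $M=2j-1$. As
$D=0$, the kernel $\tilde\nu_I$ involves only derivatives of order at most $M$ at $y-x-a=0$. There
$\phi_{j,\Lambda}$ vanishes to order $2j$, so $\phi_{j,\Lambda}\tilde\nu_I=0$. Hence, for $j$ large,
\[ \EE\sup_x\mathbf Q^{\sigma_\eps}_x\big(|\psi_I|>2^{-\gamma n}\big)
\lesssim2^{2j(\gamma-H)n}\,C_1^n\,2^{-\iota(2j-1)n}\lesssim8^{-n}. \]
The event is open, so the bound passes to $\mathbf Q_x$ by Fatou's lemma along an almost surely
convergent subsequence. Thus $\sum_I\sup_x\mathbf Q_x(|\psi_I|>|I|^\gamma)<\infty$ almost surely.
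The Borel--Cantelli lemma and dyadic chaining conclude the proof.
\end{proof}

\begin{remark}\label{rem:large}
Let $\alpha<-1/2H$. The field $v^\eps(y)=\eps^{-\alpha}b^\eps(\eps y)$ is smooth, its size and
correlation length are of order one, and its period is $2\pi/\eps$. Let $g=\eps^c$ with any
$0<c<1/2H-1$, and consider
\[ \dd Z_t=g\,v^\eps(Z_t)\,\dd t+\dd B_t . \]
The process $\eps Z_{t\eps^{-1/H}}$ solves~\eqref{eq:ode}, driven by a rescaled fBm, with symbol
$g\eps^{1-1/H-\alpha}\sigma_\eps$. This symbol satisfies~\eqref{eq:g}, so
Theorem~\ref{th:general}(i) applies. The drift part of $Z$ is therefore asymptotically Brownian,
with diffusivity of order $g^2$, on all time scales from order $g^{-2/(1-2H)}$ to order
$g^{-2-2/c}$. It dominates $B$ beyond the first of these scales. The exponent $c$ may be taken
arbitrarily small.
\end{remark}

\end{document}
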